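\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hF}{h_{\mathrm{Fal}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\calclayout

\begin{document}

\title{Higher powers in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
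Let $k\geq 3$. We show that $N$ consecutive terms of an arithmetic progression include $\ll N^{1/\tau(k)+\epsilon}$ perfect $k$th powers, uniformly in the progression, where $\tau$ is the divisor function. This passes the exponent $1/2$ for every composite $k$. Over any number field containing the $k$th roots of unity we obtain the optimal exponent $1/k$, which is the one predicted by the analogue of Rudin's conjecture for higher powers. Over $\Z$ we reach the exponent $1/k$ when the common difference has $O(N^{1/k})$ distinct prime factors.
\end{abstract}

\maketitle

\section{Introduction}
For integers $k\geq 2$, $q\geq 1$ and $a$, let
\[Q_k(N;q,a)\coloneqq\#\{1\leq n\leq N: a+qn\text{ is a $k$th power}\}.\]
The problem is to bound this number independently of the progression, that is, to estimate
\[Q_k(N)\coloneqq\max_{a,q}Q_k(N;q,a).\]
The progression $1,2,\dots,N$ shows that $Q_k(N)\gg N^{1/k}$.

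Rudin~\cite{Rudin} conjectured that $Q_2(N)\ll N^{1/2}$. Szemer\'edi~\cite{Szemeredi} proved that $Q_2(N)=o(N)$. Bombieri, Granville and Pintz~\cite{BGP} obtained the bound $N^{2/3+o(1)}$, and Bombieri and Zannier~\cite{BZ} lowered the exponent to $3/5$. Kravatskiy~\cite{Kravatskiy} has recently derived the conjecture from the $abc$ conjecture. For higher powers one expects that
\begin{equation}\label{eq:conj}
Q_k(N)\ll_{k,\epsilon}N^{1/k+\epsilon}.
\end{equation}
Bourgain and Demeter~\cite{BD} conjecture this with a power of $\log N$ in place of $N^{\epsilon}$. It is remarked in~\cite{BGP} that the method there should give the exponent $3/5+\epsilon$ for cubes and $1/2+\epsilon$ for $k\geq4$. That method attaches a curve to three or more terms found by the pigeonhole principle, and three terms correspond to the exponent $1/2$. We know of no earlier bound for any $Q_k(N)$ with a smaller exponent. Write $\tau(k)$ for the number of divisors of $k$.

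\begin{theorem}\label{thm:Z}
For every $k\geq3$ and $\epsilon>0$,
\[Q_k(N)\ll_{k,\epsilon}N^{1/\tau(k)+\epsilon}.\]
\end{theorem}

The exponent $1/\tau(k)$ is $1/2$ for prime $k$, $1/3$ for fourth powers, $1/4$ for sixth powers and $1/6$ for twelfth powers. Since $\tau(k)<k$, this falls short of~\eqref{eq:conj}, which remains open over $\Z$. The loss is caused by the lack of roots of unity in $\Q$, and it disappears once they are adjoined.

Let $K$ be a number field of degree $d$. The role of an interval is played by
\[\B(N)\coloneqq\{n\in\OO_K:|\sigma(n)|\leq N^{1/d}\text{ for all }\sigma:K\hookrightarrow\C\},\]
which has $\asymp_K N$ elements. Define
\[Q_{k,K}(N)\coloneqq\max_{a\in K,\ q\in K^*}\#\{n\in\B(N):a+qn\text{ is a $k$th power in }K\},\]
and let $\tau_K(k)$ be the number of irreducible factors of $X^k-1$ over $K$.

\begin{theorem}[Progressions in number fields]\label{thm:K}
For every $k\geq3$ and $\epsilon>0$,
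\[Q_{k,K}(N)\ll_{K,k,\epsilon}N^{1/\tau_K(k)+\epsilon}.\]
If $K$ contains the $k$th roots of unity, then $Q_{k,K}(N)=N^{1/k+o(1)}$.
\end{theorem}

This determines the exponent for cubes in the Eisenstein integers and for fourth powers in the Gaussian integers. Since $\tau_\Q(k)=\tau(k)$, it also contains Theorem~\ref{thm:Z}.

Over $\Z$, Bourgain and Demeter~\cite{BD} proved that $Q_k(N;q,a)\ll_k\tau(q)^{k-1}N^{1/k}$, as a case of a bound for polynomial values, and asked how far the exponent of $\tau(q)$ can be lowered. For $k$th powers we remove this factor altogether, at the cost of adding the number $\omega(q)$ of primes dividing $q$.

\begin{theorem}[Common differences with few prime factors]\label{thm:omega}
For every $k\geq3$,
\[Q_k(N;q,a)\ll_k N^{1/k}+\omega(q).\]
\end{theorem}

In particular, the conjectured bound holds with no logarithmic loss for all $q\leq\exp(N^{1/k})$.

Theorem~\ref{thm:K} comes from Gallagher's larger sieve~\cite{Gallagher}. The sieve learns nothing from a prime dividing $q$, and nothing obviously prevents $q$ from being divisible by every prime up to $N$. Most of our work goes into ruling this out. Put $t=a/q$, and call a prime $\p$ of $K$ a \emph{pole} of $t$ if $v_\p(t)<0$. We write $|\fa|$ for the norm of an ideal $\fa$.

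\begin{theorem}[Scarcity of small poles]\label{thm:poles}
Let $k\geq 3$ and $0<\delta,\eta<1$, and let $N$ be sufficiently large in terms of $K,k,\delta,\eta$. Suppose that $t\in K$, that $S\subseteq\B(N)$ has at least $N^{\delta}$ elements, and that the numbers $t+n$ with $n\in S$ lie in a single coset of $(K^*)^k$ in $K^*$. Then
\[\sum_{\substack{|\p|\leq N\\ v_\p(t)<0}}\frac{\log|\p|}{|\p|}\leq\eta\log N.\]
\end{theorem}

No bound on the height of $t$ is assumed, and the statement is trivial when that height is $O(\log N)$. For larger heights we argue as follows. Four elements of $S$ give a point of bounded degree on a fixed Fermat curve. Letting $t$ tend to infinity gives boundedly many further points, all of small height, and the first point is congruent to one of these at each pole of $t$ outside a small set. As in the work of Darmon and Granville~\cite{DG}, these points lift to any fixed \'etale cover with controlled ramification. By a construction of Bogomolov and Tschinkel~\cite{BT}, one such cover carries a family of abelian surfaces with quaternionic multiplication. Families of this kind were applied to rational points by Alp\"oge~\cite{Alpoge}.

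We thus have an abelian surface of large height which, at the poles, has the same reduction as one of a few surfaces of small height. Isogeny estimates show that it is not isogenous to any of them. One then expects the poles to have density zero, as in Rajan's theorem~\cite{Rajan}, but we need this among the primes up to $N$ and uniformly in $t$. By iterating the Faltings--Serre method we confine the poles to a small proportion of the Frobenius elements in a field of bounded degree and discriminant $N^{O(1)}$. We then choose the four elements of $S$ so that the Chebotarev theorem of Lemke Oliver and Smith~\cite{LOS} applies to this field. The larger sieve has also been combined with Galois representations, in a different way, in Xu's work on products of terms in progression~\cite{Xu}.

The proof of Theorem~\ref{thm:omega} is independent of the rest of the paper. There the $k$th powers give nearly orthogonal vectors in a space of dimension $O(\omega(q)+1)$.

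Throughout, $k\geq 3$ and $h$ is the absolute logarithmic Weil height. Unless stated otherwise, implied constants and quantities described as bounded depend only on $K$ and $k$.

\section{Sieving away from the poles}
In this section we deduce Theorem~\ref{thm:K} from Theorem~\ref{thm:poles}. Let $t=a/q$, let $S$ be the set of $n\in\B(N)$ for which $a+qn$ is a non-zero $k$th power, and put $s=\#S$. Since $\tau_K(k)\leq k$, we may assume that $s\geq N^{1/k}$ and that $N$ is large.

Let $g_\p\coloneqq\gcd(k,|\p|-1)$, the number of roots of $X^k-1$ modulo $\p$. The prime ideal theorem, applied to the fields defined by the irreducible factors of $X^k-1$, gives
\begin{equation}\label{eq:mertens}
\sum_{|\p|\leq s}\frac{g_\p\log|\p|}{|\p|}=\tau_K(k)\log s+O(1).
\end{equation}
Suppose that $\p$ is not a pole of $t$. The non-zero residues of the numbers $t+n$ lie in one coset of the $k$th powers modulo $\p$. So $S$ meets at most $\nu_\p\coloneqq1+(|\p|-1)/g_\p$ residue classes, and at least $s^2/\nu_\p-s$ ordered pairs of distinct elements of $S$ are congruent modulo $\p$. Each difference of two elements has norm at most $2^dN$ in absolute value. Hence
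\[\sum_{\substack{|\p|\leq s\\ v_\p(t)\geq0}}\left(\frac{s^2}{\nu_\p}-s\right)\log|\p|\leq s^2\log(2^dN).\]
Now $1/\nu_\p=g_\p/|\p|+O(|\p|^{-2})$ and $\sum_{|\p|\leq s}\log|\p|\ll s\ll N$. By~\eqref{eq:mertens} and Theorem~\ref{thm:poles} with $\delta=1/k$,
\[\tau_K(k)\log s\leq(1+k\eta)\log N+O(1).\]
As $\eta$ is arbitrary, this is the required upper bound. If $K$ contains the $k$th roots of unity then $\tau_K(k)=k$, and the $k$th powers of the elements of $\B(N^{1/k})$ show that $Q_{k,K}(N)\gg N^{1/k}$. This proves Theorem~\ref{thm:K}.

\section{A family of abelian surfaces}
Put $m=k$ if $k\geq4$, and $m=9$ if $k=3$. Let $X_m$ be the Fermat curve $\alpha^m+\beta^m=\gamma^m$, and let $\OO$ be a maximal order in the quaternion algebra over $\Q$ of discriminant $6$.

\begin{lemma}\label{lem:family}
Over $\Qbar$ there are a connected finite \'etale cover $Y\to X_m$ and a non-isotrivial principally polarised abelian scheme $\A\to Y$ of relative dimension $2$ with an action of $\OO$.
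\end{lemma}

\begin{proof}
For smooth projective curves over $\Qbar$, write $C\Rightarrow C'$ if some connected finite \'etale cover of $C$ maps onto $C'$. This relation is transitive.

If $m\geq5$, then $X_m$ maps onto the curve $v^m=u(1-u)$, which is hyperelliptic of genus $\lfloor(m-1)/2\rfloor\geq2$. If $m=4$, consider the function $(x^2+1)^2/(x^2-1)^2$ on the genus $2$ curve $y^2=x^5-x$. It is branched only over $0,1,\infty$, and all ramification indices over these points equal $4$. The same holds for $(\alpha/\gamma)^4$ on $X_4$. By Abhyankar's lemma the normalised fibre product is \'etale over $X_4$. So in every case $X_m\Rightarrow C$ for a hyperelliptic curve $C$ of genus at least $2$.

Bogomolov and Tschinkel~\cite[Proposition~1.8]{BT} proved that every such $C$ satisfies $C\Rightarrow C_0$, where $C_0$ is the curve $v^6=u(1-u)$. This is a cyclic cover of the $u$-line with ramification indices $6,6,3$, so it is uniformised by a subgroup of finite index in the $(3,6,6)$ triangle group. By Takeuchi~\cite{Takeuchi}, that group is commensurable, up to conjugation, with the group of norm one units of $\OO$. Hence a finite \'etale cover of $C_0$ over $\C$ maps onto a component $X$ of the Shimura curve attached to $\OO$ with full level $5$ structure. The cover is defined over $\Qbar$. So is the map, since $X$ has genus at least $2$. Therefore $X_m\Rightarrow X$.

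The projective curve $X$ carries a universal principally polarised abelian surface with an action of $\OO$ (see~\cite{Buzzard}). We take $\A$ to be its pullback.
\end{proof}

Let $\phi:Y\to\PP^1$ be the composite of the cover with $(\alpha/\gamma)^m$. Fix a finite Galois extension $F/K$ over which all these objects are defined. Fix also a positive integer $M$, divisible by $30k$ and by the discriminant of $F$, such that over $\OO_F[1/M]$ the curve $Y$ extends to a finite \'etale cover of the Fermat curve, and $\A$ extends to an abelian scheme over that cover. Reductions of points of $Y$ refer to this model. On it, $\phi$ is finite \'etale away from the sections $0,1,\infty$.

For $P\in Y(\Qbar)$, the fibre $A_P$ has good reduction at every prime of $F(P)$ not dividing $M$, because the model is proper. Since $\OO\otimes\Z_5$ is the ring of $2\times2$ matrices over $\Z_5$, the $5$-adic Tate module of $A_P$ is the sum of two copies of a representation
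\[\rho_P:\Gal(\Qbar/F(P))\to\GL_2(\Z_5).\]
Its determinant is the cyclotomic character. Its image is open unless $A_P$ has complex multiplication, in which case $A_P$ is geometrically isogenous to the square of a CM elliptic curve. For these facts see Ohta~\cite{Ohta}.

\subsection{Heights of isogenous fibres}

\begin{lemma}\label{lem:height}
Let $L/K$ be a Galois extension of bounded degree containing $F$, and let $P,P'\in Y(L)$. Suppose that $A_P$ has complex multiplication, or is geometrically isogenous to a $\Gal(L/K)$-conjugate of $A_{P'}$. Then
\[h(\phi(P))\ll h(\phi(P'))+1.\]
\end{lemma}

\begin{proof}
Let $\hF$ be the stable Faltings height. The determinant of the Hodge bundle of $\A$ is ample on $Y$, since $\A$ is not isotrivial. A Weil height for this line bundle agrees with $\hF(A_P)$ up to an error which is logarithmic in the height (see \cite[\S3]{Faltings} and \cite[Chapter~V, \S4]{FC}). Any two ample heights are comparable, so
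\begin{equation}\label{eq:compare}
\max\{1,\hF(A_P)\}\asymp\max\{1,h(\phi(P))\},
\end{equation}
and likewise for $P'$.

Suppose that $A$ and $A'$ are geometrically isogenous principally polarised abelian surfaces over a field of bounded degree. All homomorphisms between them are defined over the field generated by their $3$-torsion~\cite{Silverberg}, which also has bounded degree. By the theorem of Masser and W\"ustholz~\cite{MW}, there is an isogeny $A'\to A$ of degree $\ll\max\{1,\hF(A')\}^{O(1)}$. An isogeny raises $\hF$ by at most half the logarithm of its degree, so
\begin{equation}\label{eq:isogeny}
\hF(A)\ll\max\{1,\hF(A')\}.
\end{equation}
Conjugate varieties have the same height, so the second case of the lemma follows from~\eqref{eq:compare} and~\eqref{eq:isogeny}.

In the first case all endomorphisms of $A_P$ are defined over a field of bounded degree, and over that field $A_P$ is isogenous to the square of a CM elliptic curve. There are only finitely many CM $j$-invariants of bounded degree. So~\eqref{eq:isogeny} gives $\hF(A_P)\ll1$, and we conclude by~\eqref{eq:compare}.
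\end{proof}

\section{Points attached to four terms}\label{sec:points}
From here to the end of Section~\ref{sec:poles}, let $t$ and $S$ be as in Theorem~\ref{thm:poles}. Let $I=(n_0,n_1,n_2,n_3)$ consist of distinct elements of $S$. Call a prime $\p$ of $K$ \emph{good} for $I$ if $\p\nmid M$ and the six differences $n_i-n_j$ with $i<j$ have the same valuation at $\p$.

\begin{lemma}\label{lem:points}
There are a Galois extension $L/K$ of bounded degree containing $F$, and points $P,P_1,\dots,P_r\in Y(L)$ with $r\geq1$ bounded, such that:
\begin{enumerate}
\item\label{it:unram} $L/K$ is unramified at every good prime;
\item\label{it:height} $h(\phi(P_j))\ll\log N$ for all $j$, and $h(t)\ll h(\phi(P))+\log N$;
\item\label{it:cong} if $\fP$ is a prime of $L$ above a good pole of $t$, then $P\equiv P_j\bmod\fP$ for some $j$.
\end{enumerate}
\end{lemma}

We first construct the images of these points under $\phi$. We need an extension $K_1/K$ of bounded degree which is unramified at the good primes, an element $\lambda\in K_1\setminus\{0,1\}$, and a non-empty set $\Lambda\subseteq K_1\setminus\{0,1\}$ of bounded size, with the following properties. Here $v$ is any normalised valuation of $K_1$ above a good prime.
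\begin{enumerate}
\item[(a)] $v(\lambda)\equiv v(1-\lambda)\equiv0\bmod m$, and $v(\mu)=v(1-\mu)=0$ for all $\mu\in\Lambda$.
\item[(b)] If $v(t)<0$, then $v(\lambda-\mu)>0$ for some $\mu\in\Lambda$.
\item[(c)] $h(\mu)\ll\log N$ for all $\mu\in\Lambda$, and $h(t)\ll h(\lambda)+\log N$.
\end{enumerate}

\subsection{Exponents at least four}
Take $K_1=K$ and $\Lambda=\{\mu\}$, where
\[\mu=\frac{n_2-n_1}{n_2-n_0},\qquad\lambda=\mu\,\frac{t+n_0}{t+n_1}.\]
Then
\[1-\mu=\frac{n_1-n_0}{n_2-n_0},\qquad1-\lambda=(1-\mu)\frac{t+n_2}{t+n_1}.\]
The ratios $(t+n_i)/(t+n_1)$ are $k$th powers, and they are congruent to $1$ at each pole of $t$. This gives (a) and (b). Solving for $t$ gives (c).

\subsection{Cubes}
Three cubes only lead to a curve of genus $1$, so here we use the fourth term. Let $\zeta$ be a primitive cube root of unity, and put
\[c_i=\frac{n_0-n_3}{n_i-n_3}\quad(i=0,1,2),\qquad z=\frac{n_0-n_3}{t+n_3}.\]
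Then $c_0=1$, and the $c_i$ and their pairwise differences are units at every good prime. So $K_1\coloneqq K(\zeta,c_1^{1/3},c_2^{1/3})$ is unramified at the good primes. Since $c_i+z=c_i(t+n_i)/(t+n_3)$, there is $y=(y_0,y_1,y_2)\in K_1^3$ with
\begin{equation}\label{eq:cubic}
y_i^3=c_i+z\qquad(i=0,1,2).
\end{equation}
For $j=0,1,2$ define
\[\Pi_j=(y_0-\zeta^jy_1)(y_1-\zeta^jy_2)(y_2-\zeta^jy_0).\]
Expanding gives
\[\Pi_j=-\zeta^j(y_0^2y_1+y_1^2y_2+y_2^2y_0)+\zeta^{2j}(y_0y_1^2+y_1y_2^2+y_2y_0^2).\]
From these two expressions,
\begin{equation}\label{eq:Pi}
\Pi_0+\Pi_1+\Pi_2=0,\qquad\Pi_0\Pi_1\Pi_2=(c_0-c_1)(c_1-c_2)(c_2-c_0)\neq0.
\end{equation}
Set $\lambda=\psi(y)\coloneqq-\Pi_0/\Pi_2$, so that $1-\lambda=-\Pi_1/\Pi_2$. Let $\Lambda$ be the set of values of $\psi$ at the $27$ solutions of~\eqref{eq:cubic} with $z$ replaced by $0$.

If $v(z)\geq0$, the $\Pi_j$ are integral at $v$, and hence are units by~\eqref{eq:Pi}. This also applies with $z$ replaced by $0$, which proves the part of (a) concerning $\Lambda$.

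Suppose that $v(z)<0$. Then all the $y_i$ have valuation $-b$ for some positive integer $b$. Fix $i$ modulo $3$. The three numbers $y_i-\zeta^jy_{i+1}$ have valuation at least $-b$, their pairwise differences have valuation exactly $-b$, and their product is a unit. So two of them have valuation $-b$, and the third, say the one with $j=j_i$, has valuation $2b$. Since $y_i/y_{i+1}$ reduces to $\zeta^{j_i}$, we have $j_0+j_1+j_2\equiv0\bmod3$. Thus the $j_i$ are all equal or all distinct. Accordingly the valuations of the $\Pi_j$ are $6b,-3b,-3b$ in some order, or are all zero. Their differences are divisible by $9$, which completes the proof of (a).

If $v(t)<0$, then $v(z)>0$, and each $y_i$ is congruent to a cube root of $c_i$. As $\Pi_2$ is a unit, (b) follows.

The first bound in (c) is clear. For the second, recall that if $\pi$ is a polynomial map with finite fibres on a locally closed subvariety of affine space over $\Qbar$, then $h(x)\ll_\pi h(\pi(x))+1$. Indeed, on each irreducible component every coordinate satisfies an equation whose coefficients are polynomials in $\pi(x)$, the leading one not identically zero. This gives the bound away from a proper closed subset, which is handled by induction on the dimension.

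Apply this to the variety of tuples $(c_1,c_2,z,y,\lambda)$ with $1,c_1,c_2$ distinct which satisfy~\eqref{eq:cubic} and $\lambda=\psi(y)$, and to the projection to $(c_1,c_2,\lambda)$. For fixed $c_1,c_2$, the curve~\eqref{eq:cubic} is irreducible by Kummer theory. It has a place over $z=\infty$ at which $y_0/y_1=y_1/y_2=1$, and the valuation computation above shows that $\psi$ vanishes there. Since $\psi$ is not identically zero, it is non-constant, and the fibres are finite. Hence $h(z)\ll h(\lambda)+\log N$, which gives (c).

\subsection{Lifting the points}
\begin{proof}[Proof of Lemma~\ref{lem:points}]
Choose $P\in\phi^{-1}(\lambda)$, and let $P_1,\dots,P_r$ be all the points of $\phi^{-1}(\Lambda)$. Let $L$ be the Galois closure over $K$ of the field generated by $F$, $K_1$ and these points. Its degree is bounded, and~\eqref{it:height} is (c).

The image of $P$ on $X_m$ is defined over $FK_1(\lambda^{1/m},(1-\lambda)^{1/m})$ for a suitable choice of roots. By (a), this field is unramified at the good primes. The cover $Y\to X_m$ is finite \'etale on proper models over $\OO_F[1/M]$, so adjoining $P$ causes no ramification away from $M$. The same applies to each $P_j$, which proves~\eqref{it:unram}.

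Let $\fP$ lie above a good pole. By (a) and (b), $\lambda\equiv\mu\not\equiv0,1,\infty\bmod\fP$ for some $\mu\in\Lambda$. The fibre of $\phi$ over $\mu$ is finite \'etale and split over the local ring at $\fP$. So every point over $\mu\bmod\fP$ is the reduction of some $P_j$, which proves~\eqref{it:cong}.
\end{proof}

\section{Separating the traces of Frobenius}
The aim of this section is the following lemma.

\begin{lemma}\label{lem:field}
There are constants $C_1=C_1(K,k)$ and $D=D(K,k,\eta)\geq 2$ such that the following holds whenever $h(t)\geq C_1\log N$. For every $I$ there are a Galois extension $E/K$ of degree at most $D$, unramified at the good primes, and a union of conjugacy classes $Z\subseteq\Gal(E/K)$ with $\#Z\leq\frac12\eta[E:K]$, which contains the Frobenius class of every good pole of $t$.
\end{lemma}

\subsection{Passing to a bounded quotient}
We iterate the argument behind Faltings' finiteness theorem for Galois representations~\cite[\S6]{Faltings}, dividing at each step by the largest possible power of the prime, as in Serre's version of the method. The point is that the bound does not depend on these powers.

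\begin{lemma}\label{lem:serre}
Let $G$ be a profinite group and $V:G\to\GL_n(\Z_5)$ a continuous representation. Let $\Phi(g)=\ell(V(g))$, where $\ell$ is a $\Q_5$-linear form on $n\times n$ matrices. Suppose that the zero set of $\Phi$ has empty interior. Then $G$ has an open normal subgroup $U$, of index bounded in terms of $n$ and $\eta$, such that the zero set meets at most $\frac12\eta[G:U]$ cosets of $U$.
\end{lemma}

\begin{proof}
Put $G_0=G$ and $J=5^{n^2}$. Given an open normal subgroup $G_i$, let $R_i$ be the $\Z_5$-span of $V(G_i)$. This is a ring, and a free $\Z_5$-module of rank at most $n^2$. Let $G_{i+1}$ be the kernel of $G_i\to(R_i/5R_i)^*$. It is open, and of index at most $J$ in $G_i$. It is normal in $G$, because conjugation by $V(G)$ preserves $R_i$.

Consider a coset $gG_i$. By assumption, the map $x\mapsto\ell(V(g)x)$ is non-zero on $R_i$, so its image is $5^b\Z_5$ for some $b\in\Z$. Since $V(G_i)$ spans $R_i$, there is $g'\in G_i$ for which $\Phi(gg')$ has valuation $b$. For $g''\in G_{i+1}$ we have $V(g'g'')-V(g')\in5R_i$, so $\Phi(gg'g'')$ also has valuation $b$.

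Thus every coset of $G_i$ contains a coset of $G_{i+1}$ on which $\Phi$ has no zero. By induction, the proportion of cosets of $G_i$ which contain a zero is at most $(1-1/J)^i$, while $[G:G_i]\leq J^i$. Take $U=G_i$ for the least $i$ with $(1-1/J)^i\leq\eta/2$.
\end{proof}

\subsection{Non-vanishing on every coset}
The poles need not split in $L$, so traces must be compared on the whole Galois group of $K$.

\begin{lemma}\label{lem:coset}
Let $L/K$ be a Galois extension of degree $e$ containing $F$, and let $P,P'\in Y(L)$. Suppose that $A_P$ has no complex multiplication and is not geometrically isogenous to any $\Gal(L/K)$-conjugate of $A_{P'}$. Then the zero set of
\[g\mapsto\tr\rho_P(g^e)-\tr\rho_{P'}(g^e)\]
has empty interior in $\Gal(\Qbar/K)$.
\end{lemma}

\begin{proof}
Write $G=\Gal(\Qbar/K)$, $H=\Gal(\Qbar/L)$ and $\rho=\rho_P|_H$. Let $\rho_1,\dots,\rho_e$ be the conjugates of $\rho_{P'}|_H$ under representatives of $G/H$. They are attached to the conjugates of $A_{P'}$, and have the same determinant as $\rho$. Suppose that the function vanishes on $gU$, where $U\subseteq H$ is an open normal subgroup of $G$. Put $W_i=U\cap\ker\rho_i$ and $W=\bigcap_iW_i$. Then $W$ is normal in $G$, so $(gw)^e\in g^eW$ for $w\in W$. It follows that
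\begin{equation}\label{eq:constant}
\tr\rho((gw)^e)\text{ is independent of }w\in W.
\end{equation}

We first show that $\rho(W)$ is open in $\SL_2(\Z_5)$. The group $\rho(W_i)$ is closed in $\SL_2(\Z_5)$ and is normalised by the open group $\rho(H)$, so its Lie algebra is $0$ or $\mathfrak{sl}_2$. Suppose it is $0$. Then the Lie algebra of $(\rho\times\rho_i)(H)$ injects into the second factor of $\mathfrak{gl}_2\times\mathfrak{gl}_2$ and surjects onto the first. It is therefore the graph of an automorphism of $\mathfrak{gl}_2$, which preserves the trace because $\det\rho=\det\rho_i$. Such an automorphism is conjugation by an element of $\GL_2(\Q_5)$. So $\rho$ and $\rho_i$ are isomorphic over $\Q_5$ on an open subgroup. By Faltings' isogeny theorem~\cite[\S5]{Faltings}, this contradicts our assumption. Hence each $\rho(W_i)$ is open in $\SL_2(\Z_5)$. The closed group $W$ contains the iterated commutator $[W_1,[W_2,\dots,W_e]]$, and $[\mathfrak{sl}_2,\mathfrak{sl}_2]=\mathfrak{sl}_2$, so $\rho(W)$ is open too.

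Let $\mathfrak{w}$ be the Lie algebra of the image of $W$ under $\Ind_H^G\rho$. It is a subalgebra of $\mathfrak{sl}_2^{\,e}$, and it surjects onto each factor since $W$ is normal in $G$. Its radical maps to zero in each factor, so $\mathfrak{w}$ is semisimple. Hence $d\rho$ maps one simple ideal $\mathfrak{s}$ of $\mathfrak{w}$ isomorphically onto $\mathfrak{sl}_2$ and kills the others.

Conjugation by $g$ permutes the simple ideals, and $g^e\in H$ preserves $\mathfrak{s}$. Let $f$ be the length of the orbit of $\mathfrak{s}$, so $f\mid e$. Then $g^f$ acts on $\mathfrak{s}\cong\mathfrak{sl}_2$ as conjugation by some $u\in\GL_2(\Q_5)$. Comparing the two descriptions of the action of $g^e$, we find that $\rho(g^e)=cu^{e/f}$ for a non-zero scalar $c$.

Take $w\in W$ whose image is the exponential of a small element of $\mathfrak{s}$. Then $x=\rho(w)$ ranges over a neighbourhood of $1$ in $\SL_2(\Z_5)$. The matrix $\rho(g^iwg^{-i})$ equals $u^{i/f}xu^{-i/f}$ if $f\mid i$, and equals $1$ otherwise. From the identity
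\[(gw)^e=(gwg^{-1})(g^2wg^{-2})\cdots(g^ewg^{-e})g^e\]
we obtain $\rho((gw)^e)=c(ux)^{e/f}$. Since $\det(ux)$ is fixed, the trace of this matrix is a polynomial of degree $e/f$ in $\tr(ux)$. The regular function $\tr(ux)$ is non-constant on $\SL_2$, so it takes infinitely many values on our neighbourhood, which is Zariski dense. This contradicts~\eqref{eq:constant}.
\end{proof}

\subsection{Constructing the field}
\begin{proof}[Proof of Lemma~\ref{lem:field}]
Take $L,P,P_1,\dots,P_r$ from Lemma~\ref{lem:points}, and put $e=[L:K]$. If $C_1$ is large enough, Lemma~\ref{lem:height} and Lemma~\ref{lem:points}\eqref{it:height} show that every pair $P,P_j$ satisfies the assumptions of Lemma~\ref{lem:coset}.

Let $G$ be the Galois group of the maximal extension of $K$ unramified at the good primes, and let $H$ be the subgroup fixing $L$. The surfaces have good reduction away from $M$, and $5\mid M$, so $\rho_P$ and the $\rho_{P_j}$ are representations of $H$. For $g\in G$ define
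\[\Phi(g)\coloneqq\prod_{j=1}^r\left(\tr\rho_P(g^e)-\tr\rho_{P_j}(g^e)\right).\]
Its zero set is a finite union of closed sets with empty interior, so it has empty interior.

Let $V_0=\Ind_H^G(\rho_P\oplus\rho_{P_1}\oplus\dots\oplus\rho_{P_r})$. The matrices $\rho_P(g^e)$ and $\rho_{P_j}(g^e)$ are diagonal blocks of $V_0(g)^e$. So $\Phi(g)$ is a homogeneous polynomial of degree $er$ in the entries of $V_0(g)$, that is, a linear form in $V_0^{\otimes er}(g)$. This representation has bounded dimension. Let $E$ be the fixed field of the subgroup given by Lemma~\ref{lem:serre}.

Let $g\in G$ be a Frobenius element at a prime above a good pole, and let $\fP$ be the restriction of this prime to $L$. Then $g^e$ is a power of a Frobenius element at $\fP$. By Lemma~\ref{lem:points}\eqref{it:cong}, $A_P$ has the same reduction at $\fP$ as some $A_{P_j}$. Hence $\Phi(g)=0$. We may therefore take $Z$ to be the image in $\Gal(E/K)$ of the set of all such $g$.
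\end{proof}

\section{Counting the poles}\label{sec:poles}
We now prove Theorem~\ref{thm:poles}. In this section implied constants may also depend on $\delta$ and $\eta$. If $\fa$ is an integral ideal with $\log|\fa|\ll\log N$, then splitting the sum at $|\p|=\log N$ gives
\begin{equation}\label{eq:few}
\sum_{\p\mid\fa}\frac{\log|\p|}{|\p|}\ll\log\log N.
\end{equation}
Applied to the denominator of $t$, this proves the theorem when $h(t)<C_1\log N$. So we may assume that Lemma~\ref{lem:field} applies.

Write $\Delta_E$ for the absolute value of the discriminant of a number field $E$. Given $0<\kappa<1$, call a non-trivial Galois extension $E/K$ \emph{$\kappa$-bad} if there are a faithful irreducible character $\chi$ of $\Gal(E/K)$ and a real number $x\geq(\log\Delta_E)^{2+[E:K]/(2\kappa)}$ such that
\[\bigg|\sum_{|\p|\leq x}\chi(\mathrm{Frob}_\p)\bigg|\geq\frac{x}{\log x}\exp\left(-c\sqrt{\log x}\right),\qquad c=\min\left\{\frac{\sqrt{\kappa}}{18},\frac{1}{29\sqrt{[E:\Q]}}\right\}.\]
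The sum is over unramified primes. We use the following form of a theorem of Lemke Oliver and Smith.

\begin{theorem}[{\cite[Theorem~1.9]{LOS}}]\label{thm:LOS}
The number of $\kappa$-bad extensions $E/K$ with $[E:K]\leq D$ and $\Delta_E\leq\Delta$ is $\ll_{K,D,\kappa}\Delta^{2\kappa}$.
\end{theorem}

Take $D$ from Lemma~\ref{lem:field}, and put $\theta=\delta/2$ and $\kappa=\theta/(28D)$.

\subsection{Choosing the four terms}

\begin{lemma}\label{lem:choice}
There are a constant $\Delta_0=\Delta_0(K,k,\delta,\eta)$ and a choice of $I$ such that every $\kappa$-bad extension $E/K$ of degree at most $D$ which is unramified at the good primes has $\Delta_E\leq\Delta_0$.
\end{lemma}

\begin{proof}
Consider the non-zero integral ideals $\fm$ with $|\fm|\leq2^dN$, and the intersections $S'$ of $S$ with residue classes modulo $\fm$. Choose $\fm$ and $S'$ to maximise $|\fm|^\theta\#S'$. Then $\#S'\geq N^\delta(2^dN)^{-\theta}\geq4$. Choose $I$ uniformly at random among the quadruples of distinct elements of $S'$.

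For a non-zero integral ideal $\fa$ and $i\neq j$, the probability that $\fm\fa$ divides $n_i-n_j$ is at most $2|\fa|^{-\theta}$. Indeed it is zero if $|\fm\fa|>2^dN$. Otherwise, by maximality, each class modulo $\fm\fa$ contains at most $|\fa|^{-\theta}\#S'$ elements of $S'$.

Let $E/K$ be Galois of degree at most $D$, and let $\fd$ be the product of the primes of $K$ which ramify in $E$ and do not divide $M$. The standard bound for the different gives
\begin{equation}\label{eq:disc}
\Delta_E\ll|\fd|^D.
\end{equation}
Suppose that $E$ is unramified at the primes which are good for $I$. Then each prime factor of $\fd$ divides one of the six ideals $(n_i-n_j)\fm^{-1}$. So one of these ideals is divisible by some $\fa\mid\fd$ with $|\fa|\geq|\fd|^{1/6}$. By the divisor bound and~\eqref{eq:disc}, this has probability
\[\ll|\fd|^{-\theta/7}\ll\Delta_E^{-4\kappa}.\]
By Theorem~\ref{thm:LOS} and dyadic summation, the sum of these probabilities over the $\kappa$-bad $E$ with $\Delta_E>\Delta_0$ is $\ll\Delta_0^{-2\kappa}$. This is less than $1$ for a suitable constant $\Delta_0$.
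\end{proof}

\subsection{Applying the Chebotarev theorem}
Take $I$ from Lemma~\ref{lem:choice}, and then $E$ and $Z$ from Lemma~\ref{lem:field}. The primes which are not good divide $M\prod_{i<j}(n_i-n_j)$. So there are $O(\log N)$ of them, and by~\eqref{eq:few} they contribute $O(\log\log N)$ to the sum in Theorem~\ref{thm:poles}.

Let $\chi$ be a non-trivial irreducible character of $\Gal(E/K)$. It is a faithful character of $\Gal(E'/K)$ for some $E'\subseteq E$, and $\log\Delta_{E'}\ll\log N$ by~\eqref{eq:disc}. By the choice of $I$, either $E'$ is not $\kappa$-bad, or $\Delta_{E'}\leq\Delta_0$. In the second case $E'$ lies in a finite list independent of $N$, to which the classical Chebotarev theorem applies. In both cases, as $N\to\infty$,
\[\sum_{\substack{|\p|\leq x\\ \p\text{ good}}}\chi(\mathrm{Frob}_\p)=o\left(\frac{x}{\log x}\right),\]
uniformly in $t$, $S$ and $x\geq x_0\coloneqq(\log N)^{3+D/(2\kappa)}$.

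Expand the indicator function of $Z$ in irreducible characters. It follows that for $x\geq x_0$ there are at most $(\frac12\eta+o(1))x/\log x$ good poles of norm at most $x$. The primes of norm less than $x_0$ contribute $O(\log\log N)$ to our sum. By partial summation,
\[\sum_{\substack{|\p|\leq N\\ v_\p(t)<0}}\frac{\log|\p|}{|\p|}\leq\left(\tfrac12\eta+o(1)\right)\log N+O(\log\log N).\]
This proves Theorem~\ref{thm:poles}, and with it Theorems~\ref{thm:Z} and~\ref{thm:K}.

\section{Few prime factors and nearly orthogonal vectors}
It remains to prove Theorem~\ref{thm:omega}. We compare the difference of two roots of a congruence with the part of the modulus which divides it, an idea found in~\cite{KS} and~\cite{CG}. As in the counting of integral points in~\cite{HV}, the resulting repulsion is then fed into a packing bound. The bound we need is due to Alon.

\begin{theorem}[{\cite[Theorem~1.1]{Alon}}]\label{thm:Alon}
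Let $s^{-1/2}\leq\gamma<1/4$. Suppose that a real $s\times s$ matrix has all diagonal entries equal to $1$ and all other entries at most $\gamma$ in absolute value. Then its rank is
\[\gg\frac{\log s}{\gamma^2\log(1/\gamma)},\]
with an absolute implied constant.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:omega}]
Let $g$ be the least positive integer such that $\gcd(a,q)\mid g^k$. Every $k$th power in the progression is a multiple of $g^k$. After dividing by $\gcd(a,q)$, it suffices to count the $1\leq n\leq N$ with
\[a+qn=bx_n^k,\qquad x_n\in\Z,\]
where $b$ is a positive integer and now $\gcd(a,q)=1$. Put $t=a/q$ and $T=\max\{1,|t|\}$. Discard the at most two $n$ with $|t+n|<1$. Keeping at least half of the rest, we obtain a set $S$ on which $t+n$ has constant sign, and we choose the $x_n$ to have constant sign too. We may assume that $s\coloneqq\#S\geq\max\{17,N^{1/k}\}$.

For $n\in S$ we have $|x_n|=(q|t+n|/b)^{1/k}$ and $T/(2N)\leq|t+n|\leq2NT$. For distinct $n,n'\in S$, the mean value theorem gives
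\[\log|x_n-x_{n'}|=A+O(\log N),\qquad A\coloneqq\frac1k\log\frac qb-\left(1-\frac1k\right)\log T.\]
Since $x_n-x_{n'}$ divides $q(n-n')$, the quotient $|x_n-x_{n'}|/\gcd(x_n-x_{n'},q)$ is at most $N$. Therefore the matrix
\[\big(\log\gcd(x_n-x_{n'},q)-A\big)_{n,n'\in S}\]
has off-diagonal entries $O(\log N)$. Its diagonal entries equal $\log q-A\geq\frac12\log q$.

If $p^e$ exactly divides $q$, the congruence $bx^k\equiv a\bmod p^e$ has at most $2k$ solutions. The contribution of $p$ to an entry depends only on $x_n$ and $x_{n'}$ modulo $p^e$. So the matrix has rank at most $2k\omega(q)+1$.

Put $u=\log q/\log N$. If $q>1$, dividing by the diagonal entry makes the other entries at most $C/u$ in absolute value, where $C=C(k)\geq1$. Suppose that $u>4C$. If $C/u\leq s^{-1/2}$, then Theorem~\ref{thm:Alon} with $\gamma=s^{-1/2}$ gives $s\ll\omega(q)+1$, and we are done. Otherwise we take $\gamma=C/u$ and find that
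\[\frac{u^2\log N}{\log u}\ll\omega(q)+1\ll\log q=u\log N,\]
so that $u\ll1$.

We are left with the case $q\leq N^{O(1)}$. The integers $x_n$ are distinct, lie in an interval of length $(qN)^{1/k}$, and occupy at most $(2k)^{\omega(q)}$ classes modulo $q$. Since $(2k)^{\omega(q)}\ll_\epsilon q^\epsilon$, we conclude that
\[s\leq(2k)^{\omega(q)}\left(N^{1/k}q^{1/k-1}+1\right)\ll N^{1/k}.\qedhere\]
\end{proof}

\end{document}
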